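\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumerate,longtable,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{ass}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\de}{\mathrm d}
\newcommand{\one}{\mathbf 1}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The reaction front of annihilating random walks]{Width and profile of the reaction front between annihilating random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

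\begin{abstract}
Two species of particles start in opposite half-spaces of $\Z^d$, perform simple random walks at the same rate, and annihilate in pairs when they meet. The zone in which they react has been studied since the work of G\'alfi and R\'acz in 1988, but for the particle system its width and shape have only been predicted. We determine both in every dimension, for Poisson initial data of arbitrary densities. The width is asymptotic to an explicit multiple of $t^{1/6}$ for $d\ge3$, of $t^{1/6}(\log t)^{1/3}$ for $d=2$, and of $t^{1/4}(\log t)^{1/2}$ for $d=1$. For $d\ge2$ the rescaled empirical measures converge to the G\'alfi--R\'acz profile. For $d=1$ they converge to a sharp interface at a Gaussian position. All moments of the annihilation profile converge, which excludes multiscaling.
The proof rests on two facts: (i) freezing the annihilated pairs yields an exact formula for the variance of the signed empirical measure in terms of the annihilation rate, and (ii) this formula and Harris' inequality give two bounds on that rate which agree asymptotically for $d\ge2$.
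\end{abstract}

\maketitle

\section{Introduction}

Many-particle limits for two species which annihilate each other are by now known in several settings, both for deterministic particles with nonlocal interactions \cite{vMM19,vMPP22} and for diffusing particles \cite{Fun99,BL01,BQ06,DFPV19}. In these limits the two densities are the positive and negative part of one signed density, and annihilation takes place on an interface without thickness. For diffusing particles, the inner structure of this interface is a classical topic of chemical physics, where it is called the \emph{reaction front} of $A+B\to\emptyset$. G\'alfi and R\'acz \cite{GR88} deduced from rate equations that its width grows like $t^{1/6}$, in agreement with later experiments \cite{KK91}. Whether the particle system obeys this law, and what replaces it in low dimensions, was much debated in the 1990s. To our knowledge, none of the resulting predictions has been proved.

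In this paper we determine the width and the profile of the front for the particle system, with exact constants, in every dimension.

We first describe the particle system, the expected continuum profiles, and the theorem which links them. We then review earlier work, explain the ideas of the proof and where they come from, and list the questions that remain.

\subsection{The discrete problem (random walks with annihilation)}

Particles on $\Z^d$ carry a sign $\pm1$ and jump to each of the $2d$ neighbouring sites at rate $1$. A particle which lands on a site with particles of the other sign annihilates with one of them. Particles of equal sign do not interact. Initially, the positive particles form a Poisson field of density $m_+>0$ on $\{x_1\ge1\}$, and the negative particles form an independent Poisson field of density $m_->0$ on $\{x_1\le0\}$. Definition~\ref{d:dyn} gives the construction.

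Let $\eta_t^\pm(x)$ be the number of living particles of sign $\pm1$ at site $x$ and time $t$, let $\rho_t^\pm(x):=\E\eta_t^\pm(x)$, and let $R_t(x)$ be the expected number of annihilations at $x$ per unit time. Then
\begin{equation}\label{mean}
 \partial_t\rho^\pm=\Delta\rho^\pm-R,
\end{equation}
where $\Delta$ is the lattice Laplacian. This system is not closed, but the mean charge $\kappa:=\rho^+-\rho^-$ solves the heat equation. Hence $\kappa_t$ changes sign near the hyperplane $x_1=a(t)$, with slope close to $J(t)$, where
\begin{equation}\label{aJ}
 a(t):=\theta\sqrt{2t},\qquad J(t):=\frac{(m_++m_-)\Phi'(\theta)}{\sqrt{2t}},\qquad \Phi(\theta)=\frac{m_-}{m_++m_-},
\end{equation}
and $\Phi$ is the standard normal distribution function. The problem is to describe $\eta^\pm$ and $R$ near this hyperplane.

\subsection{The continuum problem (profile of the front)}

G\'alfi and R\'acz close \eqref{mean} by postulating that $R=\lambda\rho^+\rho^-$. The quasi-stationary ansatz $\rho^+=Jw\,U((x_1-a)/w)$ with $\lambda Jw^3=1$ then leads to
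\begin{equation}\label{GR}
 U''(z)=U(z)\big(U(z)-z\big)\quad\text{on }\R,\qquad U-[z]_+\ \text{non-negative and bounded}.
\end{equation}
We will show that this is the correct profile for $d\ge2$, provided that
\begin{equation}\label{w2}
 w(t):=\big(\lambda J(t)\big)^{-1/3},\qquad
 \lambda:=\begin{cases}24\pi/\log t,&d=2,\\ 4d\,\gamma_d,&d\ge3,\end{cases}
\end{equation}
where $\gamma_d$ is the probability that the simple random walk never returns to its starting point. For $d=1$ the closure fails, and the correct width and profile are
\begin{equation}\label{w1}
 w(t):=\Big(\frac{\log t}{4\pi J(t)}\Big)^{1/2},\qquad U(z):=\E[z-Z]_+,
\end{equation}
where $Z$ is a standard normal variable.

\subsection{Main result: scaling limit of the front}

Theorem~\ref{t} states that, as $t\to\infty$,
\[
 \rho_t^\pm(x)\approx Jw\,U\Big(\pm\frac{x_1-a}{w}\Big),\qquad R_t(x)\approx\frac Jw\,U''\Big(\frac{x_1-a}{w}\Big).
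\]
The first relation holds locally uniformly on the scale $w$. The second holds in the sense of weak convergence together with all moments, after averaging over a time interval of length $hw^2=o(t)$, for any fixed $h>0$. In particular, for every $q>0$ the $q$-th root of the $q$-th absolute moment of the normalised annihilation profile is asymptotic to a constant times $w$, and
\[
 w\asymp t^{1/4}(\log t)^{1/2}\ \ (d=1),\qquad w\asymp t^{1/6}(\log t)^{1/3}\ \ (d=2),\qquad w\asymp t^{1/6}\ \ (d\ge3).
\]
The theorem also identifies the limit of the empirical measures. For $d\ge2$ it is deterministic, so that the two species interpenetrate on the scale $w$. For $d=1$ they stay segregated, and $w$ is the size of the fluctuations of the point which separates them.

\subsection{Related literature}

For the rate equations, the asymptotics of \cite{GR88} were proved by Schenkel, Wittwer and Stubbe \cite{SWS93}. There the closure $R=\lambda\rho^+\rho^-$ is part of the model.

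For the particle system, simulations and scaling arguments \cite{CDC91,CD93} and renormalisation group calculations \cite{LC94,HC95} indicate that the exponent $1/6$ is valid above dimension two and becomes $1/4$ in dimension one. Krapivsky \cite{Kra95} predicted the widths $t^{1/6}(\log t)^{1/3}$ for $d=2$ and $t^{1/4}$ for $d=1$. The one-dimensional case was controversial. Araujo, Larralde, Havlin and Stanley \cite{ALHS93} reported that different moments of the profile scale with different exponents, which Cornell \cite{Cor95} disputed. Barkema, Howard and Cardy \cite{BHC96} studied a stationary front by means of a heuristic noisy diffusion equation for the charge, and obtained a Gaussian profile with a logarithmic correction to the width. For the present model, Theorem~\ref{t} confirms \cite{GR88} for $d\ge3$, \cite{Kra95} for $d=2$ and the picture of \cite{BHC96} for $d=1$, and it rules out multiscaling.

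The rigorous results on two annihilating species of random walks that we know of are of two kinds. The first concerns translation invariant initial data. Bramson and Lebowitz \cite{BL91,BL01} found the order of decay of the density and, for $d<4$, the spatial structure on the diffusive scale. For unequal jump rates, including an immobile species, see \cite{CRS18,JJLS23,BP26}. The second kind consists of hydrodynamic limits of related models \cite{Fun99,BQ06,DFPV19}. These are taken on the diffusive scale, on which the front collapses to a surface. Neither kind resolves the front.

Our starting point is the work of van Meurs and Morandotti \cite{vMM19} on deterministic particles on the line. They leave annihilated pairs frozen at the point of collision. The signed empirical measure then satisfies an equation without an annihilation term, and the living particles are its positive and negative part. They also show that these parts pass to the limit if the two species are separated by finitely many points and the limits have no atoms. We use both ideas.

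\subsection{Discussion of the proof and the assumptions}

\emph{Frozen pairs}. Evaluate a solution of the backward heat equation along the path of each particle, and stop when the particle is annihilated. This gives orthogonal martingales. In their signed sum the frozen pairs cancel, as in \cite{vMM19}, but in the sum of their squares they do not. The result is the identity \eqref{var}, which expresses the variance of the charge in terms of $R$.
\smallskip

\emph{Dimension $d\ge2$}. We apply this identity at a single site, which never contains both species. Together with Harris' inequality, this bounds a local average of $R$ from below by $\lambda\rho^+\rho^-$, up to a small error. A second application of Harris' inequality, combined with time reversal, bounds $R$ from above by the same quantity. A Liouville theorem for the limit equation then selects $U$. In contrast with the derivation of the rate constant for coalescing walks by van den Berg and Kesten \cite{vdBK00}, which also uses time reversal, we need no estimate on triple encounters. For this reason the critical dimension $d=2$ needs no separate treatment.
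\smallskip

\emph{Dimension $d=1$}. Every dyadic length scale between $w$ and $\sqrt t$ contributes equally to the variance of the charge at the front. This explains the logarithm and leads to a central limit theorem. We recover the two species from the charge by the separation argument of \cite{vMM19}.
\smallskip

\emph{A priori bounds}. Both cases need bounds of the right order on the densities. We obtain them from a principle used in \cite{BL91}: if a region contains many particles but little charge, then a fixed fraction of them is soon annihilated. Here the fluctuations of the charge are in turn bounded by the square root of the density, and this closes the estimate.
\smallskip

\emph{Assumptions}. The Poisson law of the initial data is needed for Harris' inequality on path space and for the exact form of \eqref{var}. The equality of the two jump rates, which is also assumed in \cite{GR88}, makes the equation for the charge linear. The densities $m_\pm$ are arbitrary, so that the front may move.

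\subsection{Conclusion and outlook}

Theorem~\ref{t} describes the front to leading order. It leaves the following questions open.
\smallskip

\emph{Unequal jump rates}. The mean charge then no longer solves a closed equation, and even locating the front to precision $w$ needs a new argument.
\smallskip

\emph{Finer structure for $d=1$}. On the scale $w$ the interface is sharp. We expect the gap between the two species to have the smaller order $t^{1/4}$, but we do not prove this.
\smallskip

Section~\ref{s:not} fixes the notation, and Section~\ref{s:pre} gathers the tools. Section~\ref{s:disc} constructs the particle system and proves the variance identity, the two bounds on $R$ and the a priori estimates. Section~\ref{s:t} contains Theorem~\ref{t} and its proof.

\section{Notation and standing assumption}\label{s:not}

\begin{longtable}{lll}
$[u]_\pm$ & $\max\{\pm u,0\}$ & \\
$\ip fg$ & $\sum_{x\in\Z^d}f(x)g(x)$ & \\
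$\Delta f(x)$ & $\sum_{y\sim x}(f(y)-f(x))$, summed over the neighbours of $x$ & \\
$|\nabla f|^2(x)$ & $\sum_{y\sim x}(f(y)-f(x))^2$ & \\
$P_t$, $p_t$ & the semigroup $e^{t\Delta}$ and its kernel & Section~\ref{s:rw}\\
$\|\cdot\|_p$ & $L^p$-norm of a random variable & \\
$\xi_t$, $|\xi_t|$ & $\eta_t^+-\eta_t^-$ and $\eta_t^++\eta_t^-$ & \eqref{xi}\\
$\kappa_t$, $\rho_t$ & $\E\xi_t$ and $\E|\xi_t|$ & \\
$z$, $z(t,x)$ & $(x_1-a(t))/w(t)$ & \\
$\psi_{t,v}(y)$ & $[1-|y-v|/w(t)]_+$ & \\
$c$, $C$ & positive constants depending on $d$, $m_\pm$ and any subscripts &
\end{longtable}

A \emph{random walk} is always the Markov chain on $\Z^d$ with generator $\Delta$. The following assumption is in force throughout.

\begin{ass}\label{a}
The particles $(b_i,X^i,\omega_i)$, each consisting of a sign, a path and a rank, form a Poisson point process. The expected number of particles of sign $\pm1$ starting at $x$ is $\rho_0^\pm(x)$, where
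\[
 \rho_0^+(x)=m_+\one_{\{x_1\ge1\}},\qquad \rho_0^-(x)=m_-\one_{\{x_1\le0\}}.
\]
Given the signs and starting points, the paths are random walks, the ranks are uniform on $[0,1]$, and all of these are independent.
\end{ass}

When $a$, $J$, $w$ or $\lambda$ appear without argument, they are evaluated at time $t$. The number of particles in a ball of radius $w$ at the front will turn out to be of order
\begin{equation}\label{N}
 N=N(t):=Jw^{d+1}=\begin{cases}(\log t)/(4\pi),&d=1,\\ (\log t)/(24\pi),&d=2,\\ w^{d-2}/\lambda,&d\ge3.\end{cases}
\end{equation}
Note that $N\to\infty$ and that $w$ is increasing. We fix $t_0\ge3$ such that $1\le w\le\sqrt t$ and $N\ge1$ for $t\ge t_0$. The scales vary slowly: as $t\to\infty$,
\begin{equation}\label{slow}
 \frac{J(s)}{J(t)}\to1,\quad \frac{w(s)}{w(t)}\to1,\quad \frac{a(s)-a(t)}{w(t)}\to0\qquad\text{uniformly for }|s-t|\le w(t)^2\log^3t .
\end{equation}

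\section{Preliminaries}\label{s:pre}

\subsection{Random walks}\label{s:rw}

We use the local central limit theorem for $p_r$ and for its first differences; see \cite{LL10}. We also use the standard bounds
\begin{gather}
 p_r(x)+\sqrt{1+r}\,|\nabla p_r|(x)\le C(1+r)^{-d/2}e^{-2|x|/\sqrt{1+r}}\qquad(r\ge0),\label{hk}\\
 p_r(x)\ge cr^{-d/2}\quad(r\ge1,\ |x|\le2\sqrt r),\qquad \E\exp\Big(\sup_{r\le L^2}\frac{|X_r-X_0|}L\Big)\le C\quad(L\ge1),\label{hk2}
\end{gather}
where $X$ is a random walk. They follow, respectively, from shifting the contour in the Fourier integral for each coordinate by $2/\sqrt{1+r}$, from the local limit theorem, and from Doob's inequality.

Let $\gamma(s)$ be the probability that two independent random walks, started at neighbouring sites, do not meet up to time $s$. Set
\[
 g(s):=\int_0^s\sum_xp_r(x)^2\,\de r=\int_0^sp_{2r}(0)\,\de r .
\]
The difference of the two walks jumps at total rate $4d$. Hence, for $d\ge3$, we have $\gamma(s)\to\gamma_d$ and $g(s)\to1/(4d\gamma_d)$. For $d=2$ we have $\gamma(s)\sim\pi/\log s$ by \cite{DE51}, and $g(s)\sim(\log s)/(8\pi)$. Therefore, for $d\ge2$,
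\begin{equation}\label{lam}
 4d\,\gamma(s)/\lambda\to1\quad\text{and}\quad\lambda g(s)\to1\qquad\text{if }t\to\infty\text{ and }s=t^{1/3+o(1)}.
\end{equation}

If $S$ is the first coordinate of a random walk started at $0$, then $P_t\kappa_0(x)=(m_++m_-)\PP(S_t<x_1)-m_-$. We will see in Proposition~\ref{p:mart} that $\kappa_t=P_t\kappa_0$. Thus the Berry--Esseen theorem and \eqref{hk} give, for $t\ge t_0$,
\begin{equation}\label{kap}
\begin{gathered}
 |\kappa_t(x)|\le CJ\big(1+|x_1-a|\big),\qquad 0\le\kappa_t(x+e_1)-\kappa_t(x)\le CJ,\\
 |\kappa_t(x)-J(x_1-a)|\le CJ\big(1+(x_1-a)^2/\sqrt t\big).
\end{gathered}
\end{equation}

For $L\ge1$, we call $f\colon\Z^d\to\R$ \emph{$(x,L)$-localised} if $|f|+L|\nabla f|\le e^{-|\cdot-x|/L}$. A fixed multiple of $\psi_{t,v}$ is $(v,w(s))$-localised whenever $s,t\ge t_0$ and $s/t\in[1/2,2]$. Moreover, for $\ell\ge w$,
\begin{equation}\label{tent}
 c\,e^{-|y-x|/\ell}\le w^{-d}\sum_ve^{-|v-x|/\ell}\psi_{t,v}(y)\le Ce^{-|y-x|/\ell}.
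\end{equation}

\begin{lem}[Heat flow of localised functions]\label{l:heat}
If $f$ is $(x,L)$-localised, $r\ge0$ and $\ell=\sqrt{L^2+r}$, then
\[
 |P_rf|+\ell|\nabla P_rf|\le C(L/\ell)^de^{-|\cdot-x|/(2\ell)}.
\]
\end{lem}

\begin{proof}
For $r\le L^2$, use $|\nabla P_rf|\le P_r|\nabla f|$ and $\sum_vp_r(v)e^{|v|/\ell}\le C$. For $r\ge L^2$, use $|\nabla P_rf|\le|\nabla p_r|*|f|$, the bound \eqref{hk}, and $\sum_v|f(v)|e^{|v-x|/(2\ell)}\le CL^d$.
\end{proof}

\subsection{Correlations and martingales}

We call a function of the particle configuration \emph{increasing} if, almost surely, it does not decrease when a positive particle is added and does not increase when a negative particle is added.

\begin{lem}[Harris' inequality, {\cite[Theorems~20.2 and~20.4]{LP18}}]\label{l:harris}
Two square integrable increasing functions of a Poisson process have non-negative covariance.
\end{lem}

Let $M$ be a square integrable martingale on $[0,t]$ with $M_0=0$. Suppose that its jumps are bounded by a constant $\beta$, and let $V$ be its predictable quadratic variation at time $t$. The Burkholder--Rosenthal inequality \cite{Bur73,LLP80} states that
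\begin{equation}\label{BR}
 \|M_t\|_p\le C_p\big(\|V\|_{p/2}^{1/2}+\beta\big),\qquad p\ge2.
\end{equation}
It applies in particular to centred sums of independent bounded variables, and to centred sums of a bounded function over a Poisson process. In both cases $V$ is the variance. The martingale central limit theorem \cite[Chapter~VIII, Section~3]{JS03} states that if, along a sequence of such martingales, $\beta\to0$ and $V$ converges in probability to a constant, then the terminal values converge in law to the centred normal distribution with that variance.

\subsection{A Liouville theorem for the profile equation}

\begin{lem}\label{l:liou}
There is at most one continuous distributional solution $u=u(\sigma,z)$ of
\begin{equation}\label{PDE}
 \partial_\sigma u=\partial_z^2u-u(u-z)\qquad\text{on }\R^2
\end{equation}
for which $u-[z]_+$ is non-negative and bounded. If it exists, then $u(\sigma,z)=U(z)$, where $U$ is the unique solution of \eqref{GR}. Moreover, $U(z)-z=U(-z)$, and $U''$ is an even probability density.
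\end{lem}

\begin{proof}
Solutions are smooth by parabolic regularity. Let $u,\tilde u$ be two of them, and set $v:=u-\tilde u$, which is bounded. Since $2\tilde u\ge z$, we have
\[
 \partial_\sigma v-\partial_z^2v=-(u+\tilde u-z)v\le-v^2\qquad\text{wherever }v>0.
\]
Let $\varepsilon>0$ and $\sigma_0<\sigma_1$. If $v-(\sigma-\sigma_0)^{-1}-\varepsilon(z^2+3(\sigma-\sigma_0))$ were positive somewhere on $(\sigma_0,\sigma_1]\times\R$, it would attain a positive maximum. At that point $\partial_\sigma v-\partial_z^2v\ge\varepsilon-(\sigma-\sigma_0)^{-2}>-v^2$, a contradiction. Letting $\varepsilon\to0$ and then $\sigma_0\to-\infty$ gives $v\le0$, and by symmetry $v=0$.

The class of solutions is invariant under translations in $\sigma$ and under $u\mapsto u(\sigma,-z)+z$. Hence the solution is stationary and $U(z)-z=U(-z)$. Finally, $U''(z)=U(z)U(-z)\ge0$, and $\int U''=1$ because $U$ is convex and $U-[z]_+$ is bounded.
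\end{proof}

\section{Construction and properties of the discrete problem}\label{s:disc}

We use the construction of \cite{CRS18}, and keep the annihilated particles as in \cite{vMM19}.

\begin{defn}[Dynamics of finitely many particles]\label{d:dyn}
Consider a finite set of particles in which no two of opposite sign start at the same site. Particle $i$ follows the path $X^i$ while it is alive. When it jumps to a site with living particles of the opposite sign, it is annihilated together with the one of lowest rank among them. We denote its annihilation time by $\tau_i\in(0,\infty]$. From time $\tau_i$ on, the particle is dead and stays at $X^i_{\tau_i}$.
\end{defn}

Dead particles come in pairs of opposite sign, and no site contains living particles of both signs. Hence
\begin{equation}\label{xi}
 \xi_t:=\sum_ib_i\,\delta_{X^i_{t\wedge\tau_i}}\qquad\text{satisfies}\qquad\eta_t^\pm=[\xi_t]_\pm .
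\end{equation}
We record the annihilations in the point measure $\Lambda:=\frac12\sum_{i:\,\tau_i<\infty}\delta_{(\tau_i,X^i_{\tau_i})}$. The next lemma is the tracer construction of \cite{CRS18}; we include its short proof.

\begin{lem}[Adding one particle]\label{l:add}
Add a particle $j$ to a finite system. At every time there is exactly one particle which is alive in only one of the two systems. Either it has sign $b_j$ and is alive in the new system, or it has sign $-b_j$ and is alive in the old one. The position of this exceptional particle is a random walk started at $X_0^j$.
\end{lem}

\begin{proof}
We use induction over the jumps. Let $k$ be the exceptional particle. A jump at which $k$ is not annihilated has the same effect on all other particles in both systems. Suppose that $k$ is annihilated with $i$. If $i$ survives in the other system, then $i$ becomes exceptional, and both the sign and the system are switched. Otherwise $i$ is annihilated there with some $k'$ of sign $b_k$. Then $k'$ becomes exceptional, and neither is switched. In both cases the new exceptional particle is at the site where $k$ died. Hence the exceptional position moves precisely when the currently exceptional particle jumps.
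\end{proof}

Consider the particles which start in a finite set $A$, and add those which start in a finite set $A'\setminus A$ one by one. By Lemma~\ref{l:add}, the expected number of additions that affect a given bounded region $B$ before time $T$ is at most
\[
 C\sum_{y\notin A}\PP(\text{a random walk from $y$ visits $B$ before time }T),
\]
which is the tail of a convergent series. Thus, as $A\uparrow\Z^d$, the finite systems almost surely stabilise on bounded space-time regions, and the limit does not depend on the exhaustion. This limit is the infinite system. Its law is invariant under translations orthogonal to $e_1$, so that $\rho^\pm$ and $R$ depend on $x$ only through $x_1$.

In all these systems, $|\xi_t(x)|$ is at most the number of paths with $X_t^i=x$, which is a Poisson variable of bounded mean. Therefore
\begin{equation}\label{free}
 \|\xi_t(x)\|_p\le C_p,
\end{equation}
and moments pass to the limit $A\uparrow\Z^d$. The intensity of $\Lambda$ is
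\begin{equation}\label{R}
 R_t(x)=\sum_{y\sim x}\E\big[\eta_t^+(y)\one_{\{\eta_t^-(x)>0\}}+\eta_t^-(y)\one_{\{\eta_t^+(x)>0\}}\big].
\end{equation}
We write $\cF_s$ for the $\sigma$-algebra generated by the signs, the ranks and the paths up to time $s$.

\begin{prop}[Martingales and variance]\label{p:mart}
Let $f\colon\Z^d\to\R$ decay exponentially, let $t>0$, and set $f_s:=P_{t-s}f$ for $0\le s\le t$.
\begin{enumerate}[(i)]
\item The processes $\ip{\eta_s^\pm}{f_s}+\int_{(0,s]\times\Z^d}f_r(y)\,\de\Lambda(r,y)$ are martingales. In particular, \eqref{mean} holds and $\kappa_t=P_t\kappa_0$.
\item The process $\ip{\xi_s}{f_s}$ is a martingale with jumps bounded by $2\sup|f|$. Its predictable quadratic variation at time $t$ is $\int_0^t\ip{|\xi_s|}{|\nabla f_s|^2}\,\de s$.
\item We have
\begin{equation}\label{var}
 \Var\ip{\xi_t}f=\ip{\rho_t}{f^2}+2\int_0^t\ip{R_s}{f_s^2}\,\de s .
\end{equation}
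\end{enumerate}
\end{prop}

\begin{proof}
By optional stopping, $M_s^i:=f_{s\wedge\tau_i}(X^i_{s\wedge\tau_i})$ is a martingale with predictable quadratic variation $\int_0^{s\wedge\tau_i}|\nabla f_r|^2(X_r^i)\,\de r$. Different particles never jump simultaneously, so these martingales are orthogonal. The sums below converge in $L^2$ by the decay of $f$. Summing $M^i$ over the particles of one sign gives (i). In $\sum_ib_iM_s^i$ the dead particles cancel, so this sum equals $\ip{\xi_s}{f_s}$, and (ii) follows. Since the initial configuration is Poisson, $\Var\sum_ib_iM_0^i=\E\sum_i(M_0^i)^2$. By orthogonality,
\[
 \Var\ip{\xi_t}f=\E\sum_i(M_0^i)^2+\E\sum_i\big((M_t^i)^2-(M_0^i)^2\big)=\E\sum_i(M_t^i)^2 .
\]
The living particles give the first term in \eqref{var}, and the dead particles give the second.
\end{proof}

\begin{prop}[Consequences of monotonicity]\label{p:mono}
Let $t\ge2t_0$ and $x,y\in\Z^d$.
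\begin{enumerate}[(i)]
\item The functions $\rho_t^+$ and $-\rho_t^-$ are non-decreasing in $x_1$, and $|\rho_t^\pm(x)-\rho_t^\pm(y)|\le CJ|x-y|$. This holds for all $t\ge t_0$.
\item If $|f|\le\bar f$ and $\bar f$ decays exponentially, then $\Var\ip{\eta_t^\pm}f\le\Var\ip{\xi_t}{\bar f}$.
\item We have
\begin{equation}\label{low}
 \rho_t^+(x)\rho_t^-(x)\le\int_0^t\sum_vp_r(x-v)^2R_{t-r}(v)\,\de r .
\end{equation}
\item For $1\le s\le t/2$,
\begin{equation}\label{up}
 R_t(x)\le4d\,\gamma(s)\,\rho_{t-s}^+(x)\rho_{t-s}^-(x)+CJ\sqrt s\,\rho_{t-s}(x)+CJ^2s .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{l:add}, adding a particle can only lengthen the lives of the particles of the same sign and shorten those of the other sign. We apply this fact and Lemma~\ref{l:harris} to the finite systems, and pass to the limit.

(i) Removing the negative particles which start on $\{x_1=0\}$ and adding positive ones there shifts the law of the initial data by $-e_1$. This gives the monotonicity. The increments of $\rho_t^+$ and $-\rho_t^-$ are thus non-negative, and they add up to those of $\kappa_t$. Now use \eqref{kap}.

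(ii) All variables $\eta_t^+(x)$ and $-\eta_t^-(y)$ are increasing, so any two of them have non-negative covariance. Expanding both variances gives the claim.

(iii) Colour each particle red or blue by an independent fair coin. The numbers $n_1,n_2$ of red and blue living positive particles at $x$ are increasing functions of the coloured Poisson process. Hence
\[
 \tfrac14\E\big[\eta_t^+(x)(\eta_t^+(x)-1)\big]=\E[n_1n_2]\ge\E n_1\,\E n_2=\tfrac14\rho_t^+(x)^2,
\]
and likewise for the negative particles. Since $\eta_t^+(x)\eta_t^-(x)=0$, it follows that
\[
 \Var\xi_t(x)-\rho_t(x)=\sum_\pm\E\big[\eta_t^\pm(x)(\eta_t^\pm(x)-1)\big]-\kappa_t(x)^2\ge2\rho_t^+(x)\rho_t^-(x).
\]
Compare this with \eqref{var} for $f=\one_{\{x\}}$.

(iv) Let $\hat p_s$ be the transition kernel of two independent random walks killed when they meet. It is symmetric. If two particles of opposite sign are alive at time $t$, then they were alive at time $t-s$ and their paths have not met since. Therefore
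\[
 \E[\eta_t^+(x)\eta_t^-(y)]\le\sum_{x',y'}\E[\eta_{t-s}^+(x')\eta_{t-s}^-(y')]\;\hat p_s\big((x,y),(x',y')\big).
\]
By Lemma~\ref{l:harris} and (i), the expectation on the right is at most
\[
 \rho_{t-s}^+(x')\rho_{t-s}^-(y')\le\big(\rho_{t-s}^+(x)+CJ|x'-x|\big)\big(\rho_{t-s}^-(x)+CJ|y'-x|\big).
\]
For $y\sim x$, the measure $\hat p_s((x,y),\cdot)$ has mass $\gamma(s)$, and its second moment about $(x,x)$ is at most $Cs$. The same estimate holds with the signs exchanged. By \eqref{R}, $R_t(x)$ is at most a sum of $4d$ such terms.
\end{proof}

We turn to the a priori bounds. The first ingredient is a lower bound on the number of annihilations which holds for every configuration.

\begin{lem}[One time step]\label{l:step}
Let $t\ge t_0$, $s\ge0$, $K\ge2$, $x\in\Z^d$ and $f:=e^{-|\cdot-x|/(Kw)}$. Set $n_v^\pm:=\ip{\eta_s^\pm}{\psi_{t,v}}$. Then, with constants independent of $K$,
\begin{equation}\label{step}
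 \E\big[\ip{\eta_{s+w^2}^\pm}f\,\big|\,\cF_s\big]\le\Big(1+\frac CK\Big)\ip{\eta_s^\pm}f-\frac c{w^d}\sum_vf(v)\,\frac{n_v^+n_v^-}{n_v^++n_v^-+N}.
\end{equation}
\end{lem}

\begin{proof}
All expectations are conditional on $\cF_s$. Fix $v$. Let $I_\pm$ be the set of particles of sign $\pm1$ which are alive at time $s$ and within distance $w$ of $v$. Put $n_\pm:=\#I_\pm\ge n_v^\pm$ and $I:=I_+\cup I_-$. For $i,j\in I$ of opposite sign, set
\[
 T_{ij}:=\int_{s+w^2/2}^{s+w^2}\one_{\{X_r^i=X_r^j\}}\,\de r,\qquad T_i:=\sum_jT_{ij},\qquad W_i:=\inf_{s\le r\le s+w^2}e^{-|X_r^i-v|/w}.
\]
These are defined in terms of the unstopped paths, which are independent. By \eqref{hk}, \eqref{hk2} and \eqref{N}, we have $\E T_{ij}\ge cw^{2-d}$, $\E[T_{ij}\,|\,X^i]\le Cw^{2-d}$, $\E W_i^{-1}\le C$, and
\[
 \E[T_{ij}^2\,|\,X^i]\le Cw^{2-d}\int_0^{w^2}(1+r)^{-d/2}\,\de r\le Cw^{4-2d}N .
\]
Given $X^i$, the terms of $T_i$ are independent. Hence $\E[T_i^2/W_i]\le Cw^{4-2d}n_\mp(n_\mp+N)$ for $i\in I_\pm$.

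Let $D\subset I$ be the set of particles which are dead at time $s+w^2$. If $T_{ij}>0$, then $i\in D$ or $j\in D$. By the Cauchy--Schwarz inequality,
\[
 \big(cw^{2-d}n_+n_-\big)^2\le\Big(\E\sum_{i\in D}T_i\Big)^2\le Cw^{4-2d}\,n_+n_-(n_++n_-+N)\;\E\sum_{i\in D}W_i .
\]
Since $n_+n_-/(n_++n_-+N)$ is non-decreasing in $n_+$ and $n_-$, we obtain
\begin{equation}\label{match}
 \E\int_{(s,s+w^2]\times\Z^d}e^{-|y-v|/w}\,\de\Lambda(r,y)\ge\frac12\E\sum_{i\in D}W_i\ge c\,\frac{n_v^+n_v^-}{n_v^++n_v^-+N}.
\end{equation}
By \eqref{hk2} and Jensen's inequality,
\begin{equation}\label{Pf}
 cf\le P_rf\le(1+C/K)f\qquad\text{for }0\le r\le w^2.
\end{equation}
Moreover, $f(y)\ge cw^{-d}\sum_vf(v)e^{-|y-v|/w}$ because $K\ge2$. Inserting these bounds and \eqref{match} in Proposition~\ref{p:mart}(i) gives \eqref{step}.
\end{proof}

The second ingredient bounds the fluctuations of the charge in terms of the density. For $p\ge2$ and $T\ge t_0$, define
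\[
 \fm_p(T):=\max\bigg\{1,\ \sup_{t_0\le t\le T}\ \sup_x\frac{\|\ip{|\xi_t|}{\psi_{t,x}}\|_p}{N(t)(1+|z(t,x)|)}\bigg\}.
\]
This is finite by \eqref{free}. By \eqref{tent}, for $s\ge t_0$ and $\ell\ge w(s)$,
\begin{equation}\label{wide}
 \big\|\ip{|\xi_s|}{e^{-|\cdot-x|/\ell}}\big\|_p\le C\,\fm_p(s)\,J(s)\,\ell^d\big(|x_1-a(s)|+\ell\big).
\end{equation}

\begin{lem}[Fluctuations of the charge]\label{l:fluc}
Let $t\ge2t_0$, let $f$ be $(x,w)$-localised, and set $f_s:=P_{t-s}f$ and $\ell:=\sqrt{w^2+t-s}$. Then, for $0\le s\le t$,
\begin{equation}\label{qv}
 \big\|\ip{|\xi_s|}{|\nabla f_s|^2}\big\|_p\le C_p\,\fm_p(t)\,Jw^{2d}\ell^{-d-2}\big(w|z|+\ell\big).
\end{equation}
Moreover, $\|\ip{\xi_0-\kappa_0}{f_0}\|_p^2\le C_pN$, and
\begin{equation}\label{fluc}
 \big\|\ip{\xi_t-\kappa_t}f\big\|_p^2\le C_p\,\fm_p(t)\,(1+|z|)\times\begin{cases}N^2,&d=1,\\ N,&d\ge2.\end{cases}
\end{equation}
\end{lem}

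\begin{proof}
By Lemma~\ref{l:heat}, $|\nabla f_s|^2\le Cw^{2d}\ell^{-2d-2}e^{-|\cdot-x|/\ell}$. For $s\ge t/2$, \eqref{qv} follows from \eqref{wide} and $|a(t)-a(s)|\le C\sqrt{t-s}\le C\ell$. For $s\le t/2$, it follows from \eqref{free} and $J\ell\ge c$. Lemma~\ref{l:heat} also gives $\sum_yf_0(y)^2\le Cw^{2d}t^{-d/2}\le CN$, so the bound at time $0$ follows from \eqref{BR}.

Integrating \eqref{qv} over $s$, we find that the quadratic variation in Proposition~\ref{p:mart}(ii) has $L^p$-norm at most
\[
 C_p\,\fm_p(t)\,Jw^{2d}\int_w^{2\sqrt t}\big(w|z|\,\ell^{-d-1}+\ell^{-d}\big)\,\de\ell .
\]
This is at most $C_p\fm_p(t)N(|z|+1)$ for $d\ge2$, and at most $C_p\fm_p(t)N(|z|+\log t)$ for $d=1$. Now \eqref{fluc} follows from \eqref{BR} and \eqref{N}.
\end{proof}

\begin{prop}[A priori bounds]\label{p:apr}
For every $p\ge2$ we have $\sup_T\fm_p(T)<\infty$. Moreover, for all large $t$, all $x$ and all $q>0$,
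\begin{align}
 \rho_t(x)&\le CJw(1+|z|),\label{dens}\\
 \rho_t^\mp(x)&\le C_qJw(1+|z|)^{-q}\qquad\text{if }\pm z\ge0.\label{tail}
\end{align}
\end{prop}

\begin{proof}
Let $t$ be large, and let $f$ be as in Lemma~\ref{l:step}. We iterate that lemma along the times
\[
 s_k:=t-(n-k)w^2,\qquad k=0,\dots,n,\qquad n:=\lceil\log^2t\rceil .
\]
By \eqref{slow}, the scales at the times $s_k$ are asymptotically those at time $t$. For every $c\in(0,1)$, the quantity $(1-c)^nw^d$ decays faster than any power of $t$. We write $z_v:=z(t,v)$.
\smallskip

\emph{Step 1: the bound on $\fm_p$.} Set
\[
 H_k:=\ip{|\xi_{s_k}|}f,\qquad F_k:=w^{-d}\sum_vf(v)\big(|\ip{\xi_{s_k}}{\psi_{t,v}}|+N\big).
\]
By \eqref{kap} and \eqref{fluc}, $\|F_k\|_p\le C_{p,K}\,\fm_p(t)^{1/2}N(1+|z|)$. For $\alpha,\beta\ge0$ with minimum $m$, we have
\[
 \frac{\alpha\beta}{\alpha+\beta+N}\ge\frac{m^2}{2m+N}\ge\frac{2m-N}4=\frac{\alpha+\beta-|\alpha-\beta|-N}4 .
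\]
Hence \eqref{step} and \eqref{tent} give
\[
 \E[H_{k+1}\,|\,\cF_{s_k}]\le(1+\delta-c_0)H_k+CF_k,
\]
where $\delta=C/K$, and $c_0\in(0,1)$ does not depend on $K$. We choose $K=K(p)$ so large that $\delta\le c_0/2$ and $(1+\delta)^{p-1}(1-c_0/4)\le1-c_0/8$.

Let $Y:=\min\{H_{k+1},(1+\delta)H_k\}$. By Young's inequality,
\[
 \E Y^p\le(1+\delta)^{p-1}\,\E\big[H_k^{p-1}\big((1-\tfrac{c_0}2)H_k+CF_k\big)\big]\le(1-\tfrac{c_0}8)\E H_k^p+C_p\E F_k^p .
\]
Next, $H_{k+1}$ is at most the sum of $f(X^i_{s_{k+1}})$ over the particles alive at time $s_k$. Given $\cF_{s_k}$, this is a sum of independent variables in $[0,1]$, and by \eqref{Pf} its mean is at most $(1+\delta)H_k$. Thus \eqref{BR} gives $\|H_{k+1}-Y\|_p\le C_p(\|H_k\|_p^{1/2}+1)$. Combining the two estimates and using Young's inequality once more, we get
\[
 \|H_{k+1}\|_p\le(1-c_p)\|H_k\|_p+C_p\,\fm_p(t)^{1/2}N(1+|z|).
\]
Since $\|H_0\|_p\le C_pw^d$ by \eqref{free}, and since $\psi_{t,x}\le f$, iteration yields
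\[
 \|\ip{|\xi_t|}{\psi_{t,x}}\|_p\le\|H_n\|_p\le C_p\,\fm_p(t)^{1/2}N(1+|z|).
\]
For $t$ in a bounded interval the same bound follows from \eqref{free}. Therefore $\fm_p(T)\le C_p\fm_p(T)^{1/2}$ for all $T$, and $\fm_p$ is bounded. By Proposition~\ref{p:mono}(i), $\ip{\rho_t^\pm}{\psi_{t,x}}\ge cw^d\rho_t^\pm(x)$, which gives \eqref{dens}.
\smallskip

\emph{Step 2: the tails.} We treat $\rho^-$; the proof for $\rho^+$ is the same. By \eqref{kap}, there is a constant $z_0\ge1$ such that
\[
 \ip{\kappa_{s_k}}{\psi_{t,v}}\ge cNz_v\ge2N\qquad\text{if }z_0\le z_v\le t^{1/5}.
\]
Here we used that $t^{1/5}w=o(\sqrt t)$. For such $v$, the event $B_v:=\{\ip{\xi_{s_k}}{\psi_{t,v}}<N\}$ has probability at most $C_pz_v^{-p/2}$, by \eqref{fluc} and Step~1. Outside $B_v$ we have $n_v^+\ge n_v^-+N$, so the fraction in \eqref{step} is at least $n_v^-/2$. For a sufficiently large constant $K$, \eqref{step} and \eqref{tent} thus give
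\[
 \ip{\rho_{s_{k+1}}^-}f\le(1-c)\ip{\rho_{s_k}^-}f+Cw^{-d}\sum_vf(v)\,\E[n_v^-\one_{B_v}].
\]
Suppose that $2z_0\le z\le t^{1/5}/2$. By \eqref{wide}, $\|n_v^-\|_2\le CN(1+|z_v|)$. Hence the sites with $|v-x|\le zw/2$ contribute at most $C_pNz^{1-p/4}$ to the last term, and the other sites contribute at most $CNe^{-cz}$. As $p$ is arbitrary, iteration gives $\ip{\rho_t^-}f\le C_qNz^{-q}$ for every $q$. By monotonicity, $\ip{\rho_t^-}f\ge cw^d\rho_t^-(x)$, and \eqref{tail} follows in this range.

For $0\le z\le2z_0$, \eqref{tail} follows from \eqref{dens}. For $t^{1/5}/2\le z\le t$, it follows by monotonicity from the range already treated, with $5q$ in place of $q$. For $z\ge t$, we use $\rho_t^-(x)\le P_t\rho_0^-(x)\le Ce^{-x_1/\sqrt t}\le Ce^{-\sqrt z}$ and $Jw\ge cz^{-1/2}$.
\end{proof}

From now on we use Lemma~\ref{l:fluc} with $\fm_p$ absorbed in the constants.

\section{Statement and proof of the main theorem}\label{s:t}

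We centre the particles at the front, and define the rescaled empirical measures
\[
 \mu_t^\pm:=\frac1N\sum_{x\in\Z^d}\eta_t^\pm(x)\,\delta_{(x-ae_1)/w}.
\]
We regard them as random Radon measures on $\R^d$, with the vague topology.

\begin{thm}[Scaling limit of the reaction front]\label{t}
Let $d\ge1$ and $m_\pm>0$, let Assumption~\ref{a} hold, and let $a$, $J$ and $w$ be given by \eqref{aJ}, \eqref{w2} and \eqref{w1}. Problem \eqref{GR} has exactly one solution. Let $U$ be this solution if $d\ge2$, and let $U$ be as in \eqref{w1} if $d=1$. Then $U''$ is an even probability density, and the following statements hold as $t\to\infty$.
\begin{enumerate}[(i)]
\item For every $A>0$,
\[
 \sup_{x:\,|x_1-a|\le Aw}\bigg|\frac{\rho_t^\pm(x)}{Jw}-U\Big(\pm\frac{x_1-a}w\Big)\bigg|\to0 .
\]
\item If $d\ge2$, then $\int\varphi\,\de\mu_t^\pm\to\int_{\R^d}\varphi(y)U(\pm y_1)\,\de y$ in $L^2$ for every $\varphi\in C_c(\R^d)$. If $d=1$, then $(\mu_t^+,\mu_t^-)$ converges in law to $([y-Z]_+\,\de y,\,[y-Z]_-\,\de y)$, where $Z$ is standard normal.
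\item For every $h>0$ and every continuous $\varphi\colon\R\to\R$ of at most polynomial growth,
\[
 \frac1{hw^2J}\int_t^{t+hw^2}\sum_{k\in\Z}\varphi\Big(\frac{k-a}w\Big)R_s(ke_1)\,\de s\to\int_\R\varphi(z)U''(z)\,\de z .
\]
\end{enumerate}
\end{thm}

The proof has five steps. Steps 1 and 2 treat $d\ge2$: we extract a limit of the rescaled densities, and identify the limiting annihilation rate by \eqref{low} and \eqref{up}. Steps 3 and 4 treat $d=1$: we prove a central limit theorem for the charge, and pass to its positive and negative part. Step 5 deduces (iii) in all dimensions.

\begin{proof}
We now treat $z$ as a real variable. With $x:=\lfloor a+wz\rfloor e_1$, set
\[
 u_t^\pm(\sigma,z):=\frac{\rho^\pm_{t+\sigma w^2}(x)}{Jw},\qquad \cR_t(\sigma,z):=\frac wJ\,R_{t+\sigma w^2}(x).
\]
If $\Delta_w$ denotes the second difference quotient in $z$ with step $1/w$, then \eqref{mean} becomes
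\begin{equation}\label{resc}
 \partial_\sigma u_t^\pm=\Delta_wu_t^\pm-\cR_t .
\end{equation}
The variable $\sigma$ ranges over an arbitrary bounded interval, so that \eqref{slow} applies for large $t$. Constants may depend on the test function $\varphi$ and on $h$.
\smallskip

\emph{Step 1: compactness for $d\ge2$.} By \eqref{dens} and Proposition~\ref{p:mono}(i),
\begin{equation}\label{lip}
 0\le u_t^\pm\le C(1+|z|),\qquad |u_t^\pm(\sigma,z)-u_t^\pm(\sigma,z')|\le C\big(|z-z'|+1/w\big).
\end{equation}
We apply \eqref{up} with $s=\varepsilon_tw^2$, where $\varepsilon_t:=(\log t)^{-4}$, and divide by $J/w=\lambda(Jw)^2$. By \eqref{lam} and $\sqrt{\varepsilon_t}/\lambda\to0$, we get
\begin{equation}\label{up2}
 0\le\cR_t(\sigma,z)\le(1+o(1))\,(u_t^+u_t^-)(\sigma-\varepsilon_t,z)+o(1)(1+|z|)\le C(1+z^2),
\end{equation}
where $o(1)$ is uniform in $(\sigma,z)$. Convolving \eqref{resc} in $z$ with a smooth kernel of width $\delta$ shows that, on compact sets,
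\[
 |u_t^\pm(\sigma,z)-u_t^\pm(\sigma',z)|\le C(\delta+1/w)+C_\delta|\sigma-\sigma'| .
\]
Thus the functions $u_t^\pm$ are asymptotically equicontinuous. Every sequence $t\to\infty$ therefore has a subsequence along which $u_t^\pm$ converges locally uniformly on $\R^2$ to a continuous function $u^\pm$, and $\cR_t$ converges weakly-$*$ in $L^\infty_{\mathrm{loc}}$ to some $\cR$. By \eqref{kap}, \eqref{resc} and \eqref{up2},
\[
 u^+-u^-=z,\qquad \partial_\sigma u^+=\partial_z^2u^+-\cR,\qquad \cR\le u^+u^- .
\]
By \eqref{tail}, the function $u^+-[z]_+=\min\{u^+,u^-\}$ is non-negative and bounded on $\R^2$.
\smallskip

\emph{Step 2: $\cR=u^+u^-$, and statements (i) and (ii) for $d\ge2$.} We apply \eqref{low} at time $t':=t+\sigma w^2$ and split the integral at $r=w^2$. By \eqref{hk}, the function $cw^dp_{w^2}(\cdot-x)$ is $(x,w(t'-w^2))$-localised. Hence \eqref{var} and \eqref{fluc} give
\[
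 \int_{w^2}^{t'}\sum_vp_r(x-v)^2R_{t'-r}(v)\,\de r\le\frac12\Var\ip{\xi_{t'-w^2}}{p_{w^2}(\cdot-x)}\le Cw^{-2d}N(1+|z|).
\]
Dividing \eqref{low} by $(Jw)^2=N^2w^{-2d}$, we obtain
\begin{equation}\label{low2}
 u_t^+u_t^-\le\cR_t*\chi_t+C(1+|z|)/N .
\end{equation}
Here $\chi_t$ is the image of the measure $\lambda p_r(v)^2\,\de r$ on $(0,w^2)\times\Z^d$ under the map $(r,v)\mapsto(r/w^2,v_1/w)$. Its mass is $\lambda g(w^2)$, which tends to $1$ by \eqref{lam}. By \eqref{hk},
\[
 \int(\sigma+z^2)\,\de\chi_t(\sigma,z)\le\frac{C\lambda}{w^2}\int_0^{w^2}(1+r)^{1-d/2}\,\de r\to0;
\]
for $d=2$ this holds because $\lambda\to0$. By \eqref{up2}, translating $\varphi\in C_c^\infty(\R^2)$ by a vector $(\sigma,z)\in[0,1]\times\R$ changes $\int\varphi\,\cR_t$ by at most $C(\sigma+|z|+z^2)$. Hence $\cR_t*\chi_t\to\cR$ in distributions, and \eqref{low2} gives $u^+u^-\le\cR$.

We conclude that $u^+$ solves \eqref{PDE}. By Lemma~\ref{l:liou}, problem \eqref{GR} has a unique solution $U$, and $u^\pm(\sigma,z)=U(\pm z)$. The limit does not depend on the subsequence, which proves (i).

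For $\varphi\in C_c(\R^d)$, statement (i) gives the convergence of $\E\int\varphi\,\de\mu_t^\pm$. The function $|\varphi((\cdot-ae_1)/w)|$ is bounded by a constant times a $(\lfloor a\rfloor e_1,w)$-localised function. By Proposition~\ref{p:mono}(ii) and \eqref{fluc}, $\Var\int\varphi\,\de\mu_t^\pm\le C/N\to0$. This proves (ii).
\smallskip

\emph{Step 3: a central limit theorem for $d=1$.} Let $\varphi\in C_c^\infty(\R)$, $\bar\varphi:=\int\varphi$ and $f:=\varphi((\cdot-a)/w)$. A fixed multiple of $f$ is $(\lfloor a\rfloor,w)$-localised. With $f_s$ and $\ell$ as in Lemma~\ref{l:fluc}, set
\[
 Q_s:=\ip{|\xi_s|}{|\nabla f_s|^2},\qquad V:=\int_0^tQ_s\,\de s .
\]
We claim that $V/N^2\to\bar\varphi^2$ in $L^2$. Note that \eqref{qv} now reads
\begin{equation}\label{Q}
 \|Q_s\|_2\le CN\ell^{-2}.
\end{equation}

We first bound the variance of $V$. For $s\ge t/2$, Lemma~\ref{l:heat} and \eqref{tent} give $|\nabla f_s|^2\le Cw\ell^{-4}\sum_ve^{-|v-a|/\ell}\psi_{s,v}$. By Proposition~\ref{p:mono}(ii) and \eqref{fluc},
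\[
 (\Var Q_s)^{1/2}\le Cw\ell^{-4}\sum_ve^{-|v-a|/\ell}\,N\big(1+|z(s,v)|\big)^{1/2}\le CNw^{1/2}\ell^{-5/2}.
\]
Integrating this over $s\ge t/2$, and \eqref{Q} over $s\le t/2$, we find that $(\Var V)^{1/2}\le CN=o(N^2)$.

Next we compute $\E V$. Write $r:=t-s$. By \eqref{Q}, the ranges $r\le w^2\log t$ and $r\ge t/\log t$ contribute $O(N\log\log t)=o(N^2)$. In the remaining range, the quantities $w/\sqrt r$, $r/t$ and $|a(s)-a(t)|/\sqrt r$ tend to $0$ uniformly. We split $\rho_s=|\kappa_s|+2\min\{\rho_s^+,\rho_s^-\}$. By \eqref{tail} the second term has total mass at most $CN$, so it contributes at most $CNw^2r^{-2}=o(N/r)$ to $\E Q_s$. For the first term, let $\Gamma(\zeta):=(4\pi)^{-1/2}e^{-\zeta^2/4}$. By \eqref{kap} and the local limit theorem, at $y=a+\sqrt r\,\zeta$ we have
\[
 \frac{|\kappa_s(y)|}{J\sqrt r}=|\zeta|+o(1),\qquad \frac{r^2}{w^2}|\nabla f_s|^2(y)=2\bar\varphi^2\,\Gamma'(\zeta)^2+o(1),
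\]
locally uniformly in $\zeta$. By \eqref{kap} and Lemma~\ref{l:heat}, the product of the two left-hand sides is at most $Ce^{-c|\zeta|}$. Since $\int|\zeta|\,\Gamma'(\zeta)^2\,\de\zeta=1/(4\pi)$, we obtain
\[
 \E Q_s=\frac N{2\pi r}\big(\bar\varphi^2+o(1)\big)
\]
uniformly in this range. The integral of $1/r$ over the range is $(\frac12+o(1))\log t=(2\pi+o(1))N$. This proves the claim.

By Lemma~\ref{l:fluc}, $\Var\ip{\xi_0}{f_0}=o(N^2)$, and by \eqref{kap}, $\ip{\kappa_t}f/N\to\int y\varphi(y)\,\de y$. The martingale $\ip{\xi_s}{f_s}/N$ has jumps of size $O(1/N)$. The martingale central limit theorem therefore gives
\begin{equation}\label{clt}
 \int\varphi\,\de(\mu_t^+-\mu_t^-)\to\int\varphi(y)(y-Z)\,\de y\quad\text{in law},\qquad \Var\int\varphi\,\de(\mu_t^+-\mu_t^-)\to\bar\varphi^2 .
\end{equation}
\smallskip

\emph{Step 4: statements (i) and (ii) for $d=1$.} By \eqref{dens}, the laws of $(\mu_t^+,\mu_t^-)$ are tight. Let $(\mu^+,\mu^-)$ be a limit in law along a subsequence. Fix $\varphi_0\in C_c^\infty(\R)$ with integral $1$. By \eqref{clt}, the variable $Z:=\int y\varphi_0\,\de y-\int\varphi_0\,\de(\mu^+-\mu^-)$ is standard normal. Applying \eqref{clt} to $\varphi-\bar\varphi\varphi_0$, for which the limit is deterministic, and letting $\varphi$ run through a countable dense set, we find that almost surely
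\[
 \mu^+-\mu^-=(y-Z)\,\de y .
\]

It remains to show that $\mu^+$ and $\mu^-$ are mutually singular. We follow Step~2 in the proof of \cite[Theorem~5.1]{vMM19}. Two particles on $\Z$ cannot exchange their order without sharing a site. Hence all living negative particles stay to the left of all living positive particles. The relation $\sup\supp\mu^-\le\inf\supp\mu^+$ is closed under vague convergence, so it holds almost surely in the limit. In particular, the two supports share at most one point.

We next exclude atoms. Let $\varphi\ge0$ be smooth and supported in $[-A,A]$. By \eqref{dens}, Proposition~\ref{p:mono}(ii) and \eqref{clt},
\begin{equation}\label{sec}
 \E\Big(\int\varphi\,\de\mu^\pm\Big)^2\le\limsup_{t\to\infty}\E\Big(\int\varphi\,\de\mu_t^\pm\Big)^2\le C_A\bar\varphi^2,
\end{equation}
where $C_A$ does not depend on $\varphi$. Cover $[-A/2,A/2]$ by $O(1/\delta)$ intervals of length $\delta$. By \eqref{sec}, the expected sum of the squared masses of the atoms of $\mu^\pm$ in $[-A/2,A/2]$ is $O(\delta)$. So there are no atoms, the two measures are mutually singular, and $\mu^\pm=[y-Z]_\pm\,\de y$. This proves (ii).

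The bound \eqref{sec} also gives uniform integrability. Hence $u_t^\pm(0,\cdot)$ converges weakly to $\E[z-Z]_\pm=U(\pm z)$. The estimates \eqref{lip} hold for $d=1$ as well, so the convergence is locally uniform. This proves (i). Here $U''=\Phi'$.
\smallskip

\emph{Step 5: statement (iii).} Write the left-hand side in (iii) as $\int\varphi\,\de\nu_t$, where $\nu_t$ is a non-negative measure carried by the points $z_k:=(k-a)/w$. For $\varphi\in C_c^\infty(\R)$ and either sign, \eqref{resc} gives
\begin{equation}\label{nu}
 \int\varphi\,\de\nu_t=\frac1{hw}\sum_k\Big[\varphi(z_k)\big(u_t^\pm(0,z_k)-u_t^\pm(h,z_k)\big)+\Delta_w\varphi(z_k)\int_0^hu_t^\pm(\sigma,z_k)\,\de\sigma\Big].
\end{equation}
By (i) and \eqref{slow}, $u_t^+(\sigma,z)\to U(z)$ locally uniformly. Hence $\int\varphi\,\de\nu_t\to\int\varphi''U=\int\varphi\,U''$.

To control the tails, fix a smooth $\varphi_1$ with $\one_{[0,1]}\le\varphi_1\le\one_{[-1,2]}$. For $j\in\Z$ with $|j|\ge4$, apply \eqref{nu} to $\varphi_1(\cdot-j)$, using $u_t^-$ if $j>0$ and $u_t^+$ if $j<0$. Then \eqref{tail} gives $\nu_t([j,j+1])\le C_q|j|^{-q}$ for every $q$ and all large $t$. The convergence therefore extends to all continuous functions of at most polynomial growth.
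\end{proof}

\end{document}
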